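# Suslin's completion conjecture, the Bass–Quillen conjecture in large residue characteristic, and Kraft's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any local ring in which $r!$ is invertible. We prove that every unimodular row of length $r+1$ over $A[t_1,\dots,t_s]$ is completable, answering a question of Suslin. We deduce the Bass–Quillen conjecture for all regular local rings, ramified or not, whose residue characteristic exceeds their dimension. We also deduce that all projective modules over the invariant ring of a finite linear group in characteristic zero are free. This solves, in its unstable form, the problem of Kraft studied by Lorenz. Finally, we classify vector bundles of every rank on affine cones in characteristic zero.

## 1. Introduction

Rings are commutative and projective modules are finitely generated. A unimodular row is *completable* if it is a row of an invertible matrix or, equivalently, if its kernel is free.

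### 1.1 Three problems

**Kraft's problem.** Let $G\subset GL(V)$ be a finite group. Lorenz [Lo, §3.4.3] discusses Kraft's question [Kr] whether $\widetilde K_0(k[V]^G)=0$. The stronger question is whether the Quillen–Suslin theorem holds for $k[V]^G$: is every projective module free?

Over $\mathbb C$, freeness is known for $\dim V=2$ (Anderson [An]) and for abelian $G$ (Gubeladze [Gu]). Stable freeness was proved by Holland for fixed-point-free actions (see [Lo]) and by Pavic–Shinder [PS] for isolated singularities. In general it can be deduced from [CHWW], as we recall in §6. An early version of [PS] claimed freeness, but the claim was withdrawn [PS, Remark 2.2].

**Suslin's question**, also called the Bass–Suslin conjecture. Let $A$ be local with $r!\in A^\times$. Is every unimodular row of length $r+1$ over $A[t]$ completable? See [Ra1] and [Lam, Ch. VIII].

For noetherian $A$ of dimension $d$, this is known for $r\ge d$ and for $d\le3$ (Rao [Ra1, Ra2]). In positive characteristic it is known for $r\ge d/2+1$ (Roitman [Ro]). For a recent graded version of the case $r=d$, see [GG].

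**The Bass–Quillen conjecture.** If $A$ is regular, every projective $A[t_1,\dots,t_s]$-module should be extended from $A$.

This is known in dimension at most two [Qu], and for regular local rings that contain a field or are unramified [Lin, Po]. In dimension three, Rao [Ra1] proved it in residue characteristic greater than $3$. Li [Li] recently removed that restriction for $s=1$. To my knowledge, it was not known for all regular local rings of any fixed dimension $d\ge4$ and any fixed residue characteristic $p>0$.

### 1.2 Results

**Theorem A.** *Let $R=\bigoplus_{i\ge0}R_i$ be a graded ring in which $r!$ is invertible. Every $R$-module $P$ with $P\oplus R\cong R^{r+1}$ is extended from $R_0$.*

*In particular, if $A$ is local and $r!\in A^\times$, every unimodular row of length $r+1$ over $A[t_1,\dots,t_s]$ is completable.*

This answers Suslin's question in full, including in mixed characteristic.

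**Theorem B.** *Let $A$ be a regular noetherian ring. Suppose that for each maximal ideal $\mathfrak m$, the characteristic of $A/\mathfrak m$ is zero or greater than $\dim A_{\mathfrak m}$. Then every projective $A[t_1,\dots,t_s]$-module is extended from $A$.*

**Theorem C.** *Let $V$ be a finite-dimensional representation of a finite group $G$ over a field $k$ of characteristic zero. Then every projective $k[V]^G$-module is free.*

Theorem C fails for $G=SL_2$ (Example 6.1). For arbitrary cones, including all reductive quotients $V/\!\!/G$, we obtain a classification. Write $K_0^{(i)}$ for the Adams eigenspace of weight $i$ in $K_0\otimes\mathbb Q$.

**Theorem D.** *Let $R=k\oplus R_1\oplus\cdots$ be a finitely generated graded algebra over a field of characteristic zero. For every $r\ge1$, taking the components of $[P]$ of weights $1,\dots,r$ gives a bijection*
$$\{\text{projective $R$-modules of rank }r\}/\!\cong\ \ \longrightarrow\ \bigoplus_{i=1}^rK_0^{(i)}(R).$$
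*In particular, $P\oplus R\cong Q\oplus R$ implies $P\cong Q$ for projective $P$ and $Q$.*

We do not settle the Bass–Quillen conjecture for $p\le\dim A$, or Kraft's problem in positive characteristic.

### 1.3 Method

Motivic homotopy theory cannot see vector bundles on a singular cone $X\subset\mathbb A^N$, because $X$ is $\mathbb A^1$-contractible. We replace $X$ by the henselization $Z$ of $\mathbb A^N$ along $X$. It has the same vector bundles as $X$, and it is a limit of *smooth* affine schemes of dimension $N$.

The scheme $Z$ need not be contractible. We prove, however, that it is acyclic for torsion motivic cohomology theories (Theorem 4.1). The obstructions to extracting an $r!$-th root of one coordinate of a row, up to homotopy, are essentially torsion, so they vanish. Suslin's factorial theorem then completes the row. In mixed characteristic we extract roots near $p$ and away from $p$, and glue them.

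The strategy of reducing to a factorial row comes from [Su1, Ra1, FRS]. Section 3 adapts the rigidity argument of Suslin, Gabber and Gillet–Thomason, in the form given in [SV]. It uses Voevodsky's framed correspondences [GP]. Framed rigidity for henselian local rings is due to Ananyevskiy–Druzhinin [AD].

## 2. Results used

We use the unstable motivic homotopy category [MV], with homotopy classes written $[-,-]$, and the stable category $SH$. Put $T=\mathbb A^1/\mathbb G_m$. Let $m_\epsilon$ be the endomorphism of the sphere spectrum $\mathbf 1$ induced by $x\mapsto x^m$ on $T$. Over a field $K$,
$$m_\epsilon=\sum_{i=0}^{m-1}\langle(-1)^i\rangle\in GW(K).$$
Thus $(2a)_\epsilon=a\cdot2_\epsilon$, and $m_\epsilon=m$ if $-1$ is a square.

For $E\in SH(K)$, write $E^i(U)=\operatorname{Hom}(\Sigma^\infty U_+,E[i])$. We evaluate motivic spaces and cohomology theories on cofiltered limits of smooth affine schemes by taking filtered colimits. By continuity of $SH$ [Ho, App. C], this agrees with computing in $SH$ of the limit.

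**(F1) Factorial rows** [Su1]. If $(a_0,\dots,a_r)$ is unimodular, then $(a_0^{r!},a_1,\dots,a_r)$ is completable.

**(F2) Affine representability.** Let $U$ be smooth and affine over a field or over $\mathbb Z_{(p)}$. Then $[U,BGL_r]$ is the set of isomorphism classes of rank $r$ vector bundles on $U$ [AHW1]. Over a field, and for $n\ge3$, the set $[U,\mathbb A^n\setminus0]$ is the set of unimodular rows of length $n$ modulo the elementary group $E_n$ ([AHW2, §4.2] and [Fa, Thm. 2.1]).

In (F3)–(F6), $K$ is a perfect field.

**(F3) Morel's theorems** ([Mo]; see [HK] for finite fields). The abelian homotopy sheaves $\pi_j$, $j\ge1$, of a motivic space are strictly $\mathbb A^1$-invariant. If $M$ is strictly $\mathbb A^1$-invariant and its contraction $M_{-q}$ vanishes, then $H^i(U,M)=0$ for smooth $U$ and $i\ge q$, by the Rost–Schmid resolution.

For $n\ge3$, the space $\mathbb A^n\setminus0\simeq S^{n-1}\wedge\mathbb G_m^{\wedge n}$ is $(n-2)$-connected and has $\pi_{n-1}=\mathbf K_n^{MW}$. Its pointed self-maps are classified by their degree in $GW(K)$. Raising one coordinate to the $m$-th power has degree $m_\epsilon$.

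**(F4) Moore–Postnikov towers** ([Mo, App. B], [AFH]). Let $\mathcal E\to\mathcal B$ be a pointed map of simply connected motivic spaces, with fibre $\mathcal F$. It factors through a tower with $\mathcal E_0=\mathcal B$ and fibre sequences
$$\mathcal E_j\to\mathcal E_{j-1}\to K(\pi_j\mathcal F,j+1)\qquad(j\ge1).$$
For $U$ smooth and $j>\dim U$, the fibres of $\mathcal E(U)\to\mathcal E_j(U)$ are nonempty and connected.

**(F5) Localization** [AFH]. Simply connected motivic spaces, and more generally nilpotent ones, admit localizations at subrings of $\mathbb Q$. These have the usual universal property and localize the homotopy sheaves. If $K$ is not formally real and $n\geq2$, the fundamental class $\mathbb A^n\setminus0\to K(\mathbb Z(n),2n-1)$ is a rational equivalence. This last assertion is used only for Theorem D.

**(F6) Delooping** ([Ba], proving [BY, Conj. 6.10] in this range; see also [Fe]). Let $SH^{S^1}(K)(q)$ be the localizing subcategory of motivic $S^1$-spectra generated by the objects $\mathbb G_m^{\wedge q}\wedge U_+$ with $U$ smooth. Give it the $t$-structure generated by these objects. Suppose that $q\ge3$, or that $q=2$ and $\operatorname{char}K=0$. Then every object of the heart is the underlying $S^1$-spectrum of an object of $SH(K)$.

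## 3. Rigidity for étale neighbourhoods of the affine line

Throughout this section, $W$ is a noetherian affine scheme of finite dimension, $C$ is affine, and $t:C\to\mathbb A^1_W$ is étale. Put
$$\Pi(C)=\operatorname{Hom}_{SH(W)}(\mathbf 1,\Sigma^\infty C_+).$$
This is a module over $\operatorname{End}(\mathbf 1)$. Every section $\sigma:W\to C$ defines an element of it.

### 3.1 Framed divisors

Fix a closed immersion $\iota:C\to\mathbb A^l_W$. The map
$$C\times\mathbb A^l\to\mathbb A_W^{1+l},\qquad(c,y)\mapsto(t(c),\iota(c)+y)$$
is étale, and it restricts to a closed immersion on $C\times0$.

Let $B\subset C$ be closed and finite over $W$. Its image is closed in $(\mathbb P^1_W)^{1+l}$. Collapsing the complement and using étale excision gives
$$(\mathbb P^1)^{\wedge(1+l)}\to\mathbb A^{1+l}_W/(\mathbb A^{1+l}_W\setminus B)\simeq\big(C/(C\setminus B)\big)\wedge T^{\wedge l}.$$
We obtain a stable map $c_B:T\to C/(C\setminus B)$.

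Now let $f$ be a function on an open neighbourhood $O$ of $B$, with zero set $B$. Define $[B,f]\in\Pi(C)$ as the desuspension of
$$T\xrightarrow{c_B}C/(C\setminus B)\simeq O/(O\setminus B)\xrightarrow{(f,\mathrm{incl})}T\wedge C_+ .$$
This class does not change when $O$ shrinks, and its formation commutes with base change.

**Lemma 3.1.**

1. *The class $[B,f]$ is additive for decompositions of $B$ into disjoint closed subsets.*
2. *If $F$ is a function on $C\times\mathbb A^1$ whose zero scheme is finite over $W\times\mathbb A^1$, then $[V(F_0),F_0]=[V(F_1),F_1]$.*
3. *If $f=ug^m$ near $B$, with $u$ a unit, then $[B,f]\in m_\epsilon\Pi(C)$.*
4. *If $B=\sigma(W)$ for a section $\sigma$, and $f$ generates its ideal, then $[B,f]=a\sigma$ for a unit $a\in\operatorname{End}(\mathbf 1)$.*

*Proof.* (1) The quotient $C/(C\setminus B)$ is the wedge of the quotients belonging to the pieces. The components of $c_B$ are their collapse maps.

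(2) The class of $F$ over $W\times\mathbb A^1$ restricts to the two given classes. Apply homotopy invariance of $SH$.

(3) The map $(f,\mathrm{incl})$ factors as
$$O/(O\setminus B)\xrightarrow{(g,\mathrm{id})}T\wedge O_+\xrightarrow{x\mapsto x^m}T\wedge O_+\xrightarrow{(ux,\mathrm{incl})}T\wedge C_+.$$
The middle map is multiplication by $m_\epsilon$.

(4) Here $c_B$ is an isomorphism. The map $(f,\mathrm{incl})$ comes from a transverse morphism of smooth closed pairs $(O,B)\to(\mathbb A^1\times C,0\times C)$. By naturality of homotopy purity, it is the isomorphism $\operatorname{Th}(N_{B/C})\cong T$ given by $df$, followed by $T\wedge\sigma$. ∎

### 3.2 The rigidity statement

**Proposition 3.2.** *Let $X\subset W$ be a closed subscheme such that $(W,X)$ is a henselian pair. Assume that $t$ is an isomorphism over $\mathbb A^1_X$. Let $\sigma_0,\sigma_1:W\to C$ be the unique lifts of the sections $0,1$ of $\mathbb A^1_W$. If $m$ is invertible on $W$ and $\operatorname{Pic}(\mathbb A^1_X)$ has no $m$-torsion, then*
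$$\sigma_1-\sigma_0\in m_\epsilon\Pi(C).$$

Note that $W$ need not be local.

*Proof.* Identify $C_X$ with $\mathbb A^1_X$. An open neighbourhood of $C_X$ contains every closed subscheme of $C$ that is finite over $W$, since the closed points of such a subscheme lie over $X$. In particular it contains $\Gamma_i=\sigma_i(W)$. We may therefore replace $C$ by arbitrarily small affine open neighbourhoods of $C_X$.

The scheme $V(t-i)$ is the disjoint union of $\Gamma_i$ and a closed subscheme that misses $C_X$. After shrinking, we have $\Gamma_i=V(t-i)$ for $i=0,1$.

*Step 1: a compactification on which $\Gamma_0$ is ample.* By Zariski's main theorem, $C$ is open in a scheme $\overline C$ finite over $\mathbb P^1_W$. The subscheme $\Gamma_0$ is an affine effective Cartier divisor on $\overline C$. Hence the maps
$$H^1(\overline C,\mathcal O((a-1)\Gamma_0))\to H^1(\overline C,\mathcal O(a\Gamma_0))$$
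are surjective. These are noetherian modules, so the maps are bijective for large $a$.

For such $a$, the restriction
$$H^0(\overline C,\mathcal O(a\Gamma_0))\to H^0(\Gamma_0,\mathcal O(a\Gamma_0)|_{\Gamma_0})\cong\mathcal O(W)$$
is onto. A lift of a generator, together with the canonical section, defines a morphism $z:\overline C\to\mathbb P^1_W$ with $z^{-1}(\infty)=a\Gamma_0$.

Let $\overline C\to Y\to\mathbb P^1_W$ be the Stein factorization of $z$. The first map is surjective and is an open immersion on the quasi-finite locus of $z$. This locus contains $C_X$: for $x\in X$, the function $z$ on $\mathbb A^1_x$ has a pole exactly at $0$, so it is nonconstant.

After shrinking, $C$ is thus an open subscheme of $Y$. The fibre of the finite map $Y\to\mathbb P^1_W$ over $\infty$ is $a\Gamma_0$. So $Y$ is projective over $W$, and $\mathcal O_Y(\Gamma_0)$ is ample. Write $j:C\to Y$ for the inclusion, $D$ for its reduced complement, and $\pi:Y\to W$ for the projection.

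*Step 2: an $m$-th root.* Let $\operatorname{Pic}(Y,D)$ be the group of line bundles on $Y$ with a trivialization on $D$. The canonical section $s_i$ of $\mathcal O(\Gamma_i)$ trivializes that bundle on $D$. The Kummer sequence for $\ker(\mathbb G_{m,Y}\to\mathbb G_{m,D})$ gives an injection
$$\operatorname{Pic}(Y,D)/m\hookrightarrow H^2_{\text{ét}}(Y,j_!\mu_m)=H^2_{\text{ét}}(W,R\pi_*j_!\mu_m).$$

By Gabber's theorem [Ga], étale cohomology with torsion coefficients is unchanged on passing from $W$ to $X$. By proper base change, the restriction of $R\pi_*j_!\mu_m$ to $X$ is the direct image with compact support of $\mu_m$ along $\mathbb A^1_X\to X$. This is $\mathbb Z/m[-2]$. The last group is therefore $H^0(X,\mathbb Z/m)$.

On each geometric fibre, $\mathcal O(\Gamma_i)$ maps to the cycle class of a point of $\mathbb A^1$, which is $1$. Hence there is an isomorphism of bundles trivialized on $D$,
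$$\mathcal O(\Gamma_1-\Gamma_0)\cong L^{\otimes m}.$$

The bundle $L^{\otimes m}$ is trivial on $C$, so $L$ is trivial on $C_X$ by hypothesis. Lifting a generator shows that $L$ is trivial on an open neighbourhood $O$ of $C_X$ in $C$.

*Step 3: a homotopy.* The divisor $\Gamma_i$ is disjoint from $D$, and both $L$ and $\mathcal O(\Gamma_0)$ are trivial on it. By Serre vanishing, for large $b$ there are sections
$$g_0\in H^0(Y,L(b\Gamma_0)),\qquad g_1\in H^0(Y,\mathcal O(b\Gamma_0))$$
such that $g_i$ restricts to the given trivialization on $D$ and vanishes nowhere on $\Gamma_i$.

Both $F_0=s_0g_0^m$ and $F_1=s_1g_1^m$ are sections of $\mathcal O(\Gamma_1+mb\Gamma_0)$. They restrict to the same trivialization on $D$. So the zero scheme of
$$F=(1-\lambda)F_0+\lambda F_1$$
is closed in $Y\times\mathbb A^1$ and contained in $C\times\mathbb A^1$. It is proper and affine over $W\times\mathbb A^1$, hence finite. The line bundle is trivial on $C$, so we may regard $F$ as a function on $C\times\mathbb A^1$.

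The zero set of $F_i$ is $\Gamma_i\sqcup V(g_i)$. On $O\setminus\Gamma_i$, which contains $V(g_i)$, the function $F_i$ is a unit times an $m$-th power. Lemma 3.1 now gives units $a_0,a_1\in\operatorname{End}(\mathbf 1)$ with
$$a_0\sigma_0\equiv a_1\sigma_1\pmod{m_\epsilon\Pi(C)}.$$
Composing with $C\to W$ gives $a_0\equiv a_1$ modulo $m_\epsilon$. Thus $a_1(\sigma_1-\sigma_0)\in m_\epsilon\Pi(C)$. Since $a_1$ is a unit, the proposition follows. ∎

## 4. The henselization of a cone

Let $(\Lambda,J)$ be one of the following henselian pairs, where $k$ is a perfect field of characteristic different from $2$ and $p$ is an odd prime:
$$(k,0),\qquad(\mathbb Z_{(p)},0),\qquad(\mathbb Z_{(p)}^h,(p)).$$
Let $K$ be the fraction field of $\Lambda$, and put $K'=K(\sqrt{-1})$.

Give the coordinates of $\mathbb A^N$ positive weights. Let $X\subset\mathbb A^N_{\Lambda/J}$ be a closed subscheme defined by homogeneous polynomials of positive degree. Let $Z$ be the henselization of $\mathbb A^N_\Lambda$ along $X$. Thus $Z=\lim U$, where $U$ ranges over the affine étale $\mathbb A^N_\Lambda$-schemes that restrict to an isomorphism over $X$.

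The scheme $Z$ is noetherian of finite dimension, and the origin lifts uniquely to $o:\operatorname{Spec}\Lambda\to Z$. The generic fibre $Z_K=\lim U_K$ is a limit of smooth affine $K$-schemes of dimension $N$.

**Theorem 4.1.** *Let $E\in SH(K)$, and let $m$ be a positive integer invertible in $\Lambda$. Then $m_\epsilon$ acts bijectively on*
$$\widetilde E^i(Z_K)=\ker\big(o^*:E^i(Z_K)\to E^i(K)\big).$$

*Proof.* Scaling contracts $\mathbb A^1_X$ onto $\operatorname{Spec}\Lambda/J$. Homotopy invariance of étale cohomology gives $H^1_{\text{ét}}(\mathbb A^1_X,\mu_m)=H^1_{\text{ét}}(\Lambda/J,\mu_m)$. Since $\Lambda/J$ is local, the Kummer sequence shows that $\operatorname{Pic}(\mathbb A^1_X)$ has no $m$-torsion.

Represent $\xi\in\widetilde E^i(Z_K)$ by $\xi_U\in E^i(U_K)$. Let $C\to\mathbb A^1_Z$ be the pullback of $U$ along the weighted scaling map
$$\mathbb A^1_Z\to\mathbb A^N_\Lambda,\qquad(t,z)\mapsto t\cdot z.$$
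This map sends $\mathbb A^1_X$ into $X$, so Proposition 3.2 applies with $W=Z$. Write $\sigma_1-\sigma_0=m_\epsilon\alpha$ with $\alpha\in\Pi(C)$.

By uniqueness of lifts, the composite $Z\xrightarrow{\sigma_1}C\to U$ is the canonical map. Likewise $Z\xrightarrow{\sigma_0}C\to U$ is the constant map to the origin. Base change to $Z_K$, and let $\xi_C$ be the pullback of $\xi_U$ to $C_K$. Then
$$\xi=(\sigma_1-\sigma_0)^*\xi_C=m_\epsilon\,\alpha^*\xi_C=\alpha^*(m_\epsilon\xi_C).$$
This proves surjectivity. If $m_\epsilon\xi=0$, we can choose $U$ so that $m_\epsilon\xi_U=0$. The same formula then gives $\xi=0$. ∎

Let $\Sigma$ be the set of positive integers invertible in $\Lambda$. Call a strictly $\mathbb A^1$-invariant sheaf $M$ over $K$ *negligible* if $\Sigma^{-1}M_{K'}=0$, where $\Sigma^{-1}$ denotes localization at this set. Put $q=2$ if $\operatorname{char}K=0$, and $q=3$ otherwise.

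**Corollary 4.2.**

1. *For $m\in\Sigma$ and $i\ge1$, we have $H^i(Z_K,\mathbf K_3^{MW}/m_\epsilon)=0$.*
2. *If $M$ is negligible and $i\ge q$, then $H^i(Z_K,M)=0$.*

*Proof.* (1) The homotopy module $\mathbf K_{*+3}^{MW}/m_\epsilon$ represents these groups in $SH(K)$. They are killed by $m_\epsilon$, and the corresponding groups of $\operatorname{Spec}K$ vanish. Apply Theorem 4.1.

(2) Regard $M$ as an $S^1$-spectrum. Let $\mathcal M\to M$ be its $q$-effective cover, given by the right adjoint to the inclusion of $SH^{S^1}(K)(q)$. Then $\Omega^q_{\mathbb G_m}\mathcal M=M_{-q}$.

The functor $\Omega^q_{\mathbb G_m}$ is conservative and $t$-exact on $SH^{S^1}(K)(q)$ [BY, §6]. So $\mathcal M$ lies in the heart of that category. In particular it is connective. By (F6), it is the underlying $S^1$-spectrum of some $E\in SH(K)$.

The cofibre $\mathcal Q$ of $\mathcal M\to M$ is connective, and $(\pi_j\mathcal Q)_{-q}=0$ for all $j$. By (F3), $H^{i+j}(U_K,\pi_j\mathcal Q)=0$ for $i\ge q$ and $j\ge0$. The descent spectral sequence gives $\mathcal Q^i(U_K)=0$. Therefore
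$$E^i(Z_K)\to H^i(Z_K,M)$$
is surjective. We show that its source vanishes.

Let $\xi\in E^i(Z_K)$. Connectivity gives $E^i(K)=0$, so $o^*\xi=0$. The spectrum $\Sigma^{-1}\mathcal M_{K'}$ is $q$-effective and is killed by $\Omega^q_{\mathbb G_m}$, so it is zero. Hence $a\xi$ vanishes over $K'$ for some $a\in\Sigma$.

If $K'\ne K$, restriction followed by transfer is multiplication by the trace form $\langle2,-2\rangle=2_\epsilon$ [Ho]. So in all cases $(2a)_\epsilon\xi=0$. Since $2a\in\Sigma$, Theorem 4.1 gives $\xi=0$. ∎

**Proposition 4.3.** *Let $\mathcal E\to\mathcal B$ be a pointed map of simply connected motivic spaces over $K$, with fibre $\mathcal F$. Suppose that*

- *$\pi_1\mathcal F$ is zero, or is $\mathbf K_3^{MW}/m_\epsilon$ with $m\in\Sigma$;*
- *$\pi_j\mathcal F$ is negligible for $j\ge2$.*

*Then every homotopy fibre of $\mathcal E(Z_K)\to\mathcal B(Z_K)$ is nonempty. If $\operatorname{char}K=0$, every such fibre is also connected.*

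*Proof.* Evaluate the tower (F4) on $Z_K$. Filtered colimits preserve fibre sequences.

By Corollary 4.2, $H^{j+1}(Z_K,\pi_j\mathcal F)=0$ for all $j\ge1$. Thus the fibres of $\mathcal E_j(Z_K)\to\mathcal E_{j-1}(Z_K)$ are nonempty. In characteristic zero we also have $H^j(Z_K,\pi_j\mathcal F)=0$ for all $j\ge1$, so these fibres are connected.

Finally, all the schemes $U_K$ have dimension $N$. So the fibres of $\mathcal E(Z_K)\to\mathcal E_{N+1}(Z_K)$ are nonempty and connected. Composing these finitely many maps proves the claim. ∎

Let $\mathcal S$ denote the motivic localization of $\mathbb A^n\setminus0$.

**Lemma 4.4.** *For $n\ge3$ and $m\in\Sigma$, the map*
$$\phi:\mathcal S\to\mathcal S,\qquad\phi(x_1,\dots,x_n)=(x_1^m,x_2,\dots,x_n),$$
*satisfies the hypotheses of Proposition 4.3.*

*Proof.* By (F3), $\pi_1\mathcal F$ is $\mathbf K_3^{MW}/m_\epsilon$ if $n=3$, and zero if $n>3$.

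Now work over $K'$. There $\phi$ has degree $m$, so it is homotopic to the degree $m$ map of $S^{n-1}$ smashed with $\mathbb G_m^{\wedge n}$. Put $\mathcal S'=\mathcal S[1/m]$. Precomposition with $\phi[1/m]$ is multiplication by $m$ on the $\mathbb Z[1/m]$-module
$$[\mathcal S',\mathcal S']_*=[\mathcal S,\mathcal S']_*=(\pi_{n-1}\mathcal S')_{-n}(K').$$
It is therefore bijective, which forces $\phi[1/m]$ to be invertible. By (F5) and the long exact homotopy sequence, $(\pi_j\mathcal F)_{K'}[1/m]=0$ for all $j$. ∎

## 5. Proofs of Theorems A and B

### Proof of Theorem A

Rows of length at most two are completable. So assume $r\ge2$, and put $n=r+1$ and $m=r!$. The module $P$ is the kernel of a unimodular row $v$ of length $n$. In Steps 1–4 we assume that $R_0$ is local and show that $P$ is free.

*Step 1: reduction to a cone over $\mathbb Z_{(p)}$.* The ring $R$ is a $\mathbb Z_{(p)}$-algebra for some prime $p>r$. Take $p$ to be the residue characteristic of $R_0$ if that is positive, and any prime greater than $r$ otherwise.

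After multiplying by an element of $GL_n(R_0)$, we have $v\equiv e_1=(1,0,\dots,0)$ modulo $R_+$. Choose a row $y$ with $v\cdot y=1$, and put $b=e_1-(v_1-1)y$. Then $v\cdot b=1$ and $b\equiv e_1$ modulo $R_+$.

Introduce one variable, of the corresponding weight, for each nonzero homogeneous component of positive degree of each entry of $v$ and $b$. Let $X\subset\mathbb A^N_{\mathbb Z_{(p)}}$ be defined by the homogeneous components of $v\cdot b-1$, written in these variables. Our row is pulled back from $X$, so it suffices to treat the universal row on $X$.

Let $Z$ be the henselization of $\mathbb A^N_{\mathbb Z_{(p)}}$ along $X$. The polynomial row $v$ is unimodular on $Z$, because the ideal of $X$ lies in the Jacobson radical.

Let $Z'$ be the henselization of $Z$ along $p=0$. Henselization is transitive and commutes with quotients. Hence:

- $Z'$ is the henselization of $\mathbb A^N_{\mathbb Z_{(p)}^h}$ along $X_{\mathbb F_p}$;
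- $Z'_{\mathbb F_p}$ is the henselization of $\mathbb A^N_{\mathbb F_p}$ along $X_{\mathbb F_p}$.

So §4 applies to each of $Z[1/p]$, $Z'[1/p]$ and $Z'_{\mathbb F_p}$.

Form $\mathcal S$ and $\phi$ over $\mathbb Z_{(p)}$. For a limit $Y$ of affine étale $Z$-schemes, let $\mathcal L(Y)$ be the homotopy fibre of $\phi:\mathcal S(Y)\to\mathcal S(Y)$ over $v$. Nisnevich descent, followed by passage to filtered colimits, gives a homotopy pullback
$$\mathcal L(Z)\simeq\mathcal L(Z[1/p])\times_{\mathcal L(Z'[1/p])}\mathcal L(Z').\tag{1}$$

*Step 2: the terms in characteristic zero.* Motivic localization commutes with essentially smooth base change, in particular from $\mathbb Z_{(p)}$ to $\mathbb Q$ and to $\mathbb Z_{(p)}^h[1/p]$. By Proposition 4.3 and Lemma 4.4, both $\mathcal L(Z[1/p])$ and $\mathcal L(Z'[1/p])$ are nonempty and connected.

*Step 3: $\mathcal L(Z')$ is nonempty.* Apply Proposition 4.3 and Lemma 4.4 over $\mathbb F_p$. By (F2), there are a unimodular row $\bar w$ and a matrix $\bar\gamma\in E_n(\mathcal O(Z'_{\mathbb F_p}))$ such that
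$$v\equiv\phi(\bar w)\bar\gamma\pmod p.$$
Lift them to a row $w$ and a matrix $\gamma\in E_n(\mathcal O(Z'))$. The row $w$ is unimodular, because $p$ lies in the Jacobson radical.

Choose a row $b'$ on $Z'$ with $v\cdot b'=1$. Then $u=(\phi(w)\gamma)\cdot b'$ is congruent to $1$ modulo $p$. By Hensel's lemma, $u^{-1}=c^m$ for some unit $c$. Put
$$w'=(cw_1,u^{-1}w_2,\dots,u^{-1}w_n).$$
Then $\phi(w')=u^{-1}\phi(w)$, so $(\phi(w')\gamma)\cdot b'=1$.

It follows that $(1-\lambda)v+\lambda\,\phi(w')\gamma$ is unimodular over $\mathcal O(Z')[\lambda]$. Moreover, $\gamma$ is joined to the identity by a polynomial path in $E_n$. Thus $v$ is $\mathbb A^1$-homotopic to $\phi(w')$, and $\mathcal L(Z')$ is nonempty.

*Step 4: completing the row.* By (1) and Steps 2 and 3, $\mathcal L(Z)$ is nonempty. So there is an affine étale neighbourhood $U$ of $X$ on which $v$ is unimodular and $v=\phi\circ\omega$ in $[U,\mathcal S]$, for some $\omega\in[U,\mathcal S]$.

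Let $\kappa:\mathcal S\to BGL_r$ classify the kernel of the tautological row. The projection from the affine quadric $\sum x_iy_i=1$ to $\mathbb A^n\setminus0$ is a motivic equivalence. By (F1), the bundle classified by $\kappa\phi$ is trivial on this quadric. Hence $\kappa\phi$ is null, and so is $\kappa v$.

The scheme $U$ is smooth and affine over $\mathbb Z_{(p)}$. By (F2), the kernel of $v$ is free on $U$. Restricting to $X\subset U$ finishes the case of local $R_0$.

*Step 5: arbitrary $R_0$.* We use the Swan–Weibel homotopy $\theta:R\to R[t]$, given by $\sum a_i\mapsto\sum a_it^i$. By the local case, $P$ and $\theta^*P$ become free after localization at any prime of $R_0$. By Quillen's patching theorem [Qu], $\theta^*P$ is extended from $R$. Comparing $t=1$ with $t=0$ gives $P\cong(P/R_+P)\otimes_{R_0}R$. ∎

### Proof of Theorem B

By Quillen patching, we may assume that $A$ is local of dimension $d$, with $d!\in A^\times$. Put $R=A[t_1,\dots,t_s]$. Since $A$ is regular, $K_0(R)=K_0(A)=\mathbb Z$. So every projective $R$-module is stably free.

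Unimodular rows over $R$ of length at least $\max(3,d+2)$ are completable, by Suslin's stability theorem for polynomial rings ([Su2]; see [Lam]). Rows of length at most $d+1$ are completable by Theorem A, and rows of length two always are. Thus every unimodular row is completable. Cancelling free summands one at a time shows that every stably free module is free. ∎

## 6. Invariant rings

### Proof of Theorem C

Put $R=k[V]^G$. By Theorem A, every unimodular row over $R$ is completable, so stably free $R$-modules are free. It remains to show that $K_0(R)=\mathbb Z$.

For a finitely generated graded algebra with $R_0=k$ of characteristic zero, [CHWW, Thm. 1.2] gives
$$K_0(R)\cong\mathbb Z\oplus\operatorname{Pic}(R)\oplus\bigoplus_{i\ge1}\frac{H^i_{\rm cdh}(R,\Omega^i_{/\mathbb Q})}{d\,H^i_{\rm cdh}(R,\Omega^{i-1}_{/\mathbb Q})}.$$
Here $\operatorname{Pic}(R)=0$, because $R$ is a normal graded domain.

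The cdh sheaf $\Omega^i_{/\mathbb Q}$ has a finite filtration with quotients $\Omega^a_{k/\mathbb Q}\otimes_k\Omega^{i-a}_{/k}$. The cdh cohomology of $\Omega^b_{/k}$ is computed by the Du Bois complex [HJ]. On a finite quotient of a smooth variety, that complex is the sheaf of invariant $b$-forms [DB, Thm. 5.3]. Hence
$$H^i_{\rm cdh}(R,\Omega^b_{/k})=H^i(V,\Omega^b_{V/k})^G=0\qquad(i>0).$$
So $K_0(R)=\mathbb Z$. ∎

**Consequence for Lorenz's cohomology sets.** Let $S=k[V]$. Then *$H^1(G,GL_n(S,S_+))$ is trivial for every finite $G$ and every $n$.* In [Lo, §3.4.3] this is proved for cyclic groups acting without fixed points.

Indeed, a cocycle defines a $G$-bundle on $V$ with trivial action on the fibre at $0$. Each fixed subspace $V^H$ is connected and contains $0$, so every stabilizer acts trivially on the corresponding fibre. By [Lo, §§2.3, 2.6], the bundle descends to $V/G$, where it is trivial by Theorem C. The cocycle is therefore $g\mapsto x^gx^{-1}$ for some $x\in GL_n(S)$. Replacing $x$ by $x\,x(0)^{-1}$ puts it in $GL_n(S,S_+)$.

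**Example 6.1.** *Theorem C fails for $SL_2$ acting on $V=\mathbb C\oplus\mathbb C^2\oplus\operatorname{Sym}^3\mathbb C^2$.*

The classical description of the covariants of a binary cubic gives $\mathbb C[V]^{SL_2}=B[t]$, where
$$B=\mathbb C[f,y,z,w]/(f^2y-z^2-4w^3).$$
The ring $B$ is free of rank two over $B_1=\mathbb C[u,y,z,w]/(uy-z^2-4w^3)$, with $u=f^2$.

Let $\Gamma\subset\mathbb A^3$ be the cuspidal curve $u=z^2+4w^3=0$. The blow-up of $\mathbb A^3$ along $\Gamma$ is the union of $\operatorname{Spec}B_1$ and a smooth open set. Mayer–Vietoris and Thomason's blow-up formula [Th] give $NK_0(B_1)\cong NK_0(\Gamma)$. This group is nonzero, because $\Gamma$ is not seminormal.

The group $NK_0(B_1)$ is a $\mathbb Q$-vector space [We], so by transfer it injects into $NK_0(B)$. Hence $K_0(B[t])\neq\mathbb Z$.

## 7. Proof of Theorem D

Embed $X=\operatorname{Spec}R$ as a cone in $\mathbb A^N_k$, and let $Z$ be the henselization along $X$. Projective modules lift, uniquely up to isomorphism, along henselian pairs. So we may replace $X$ by $Z$.

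On $K$-theory and on motivic cohomology, $m_\epsilon$ acts as $m$. By Theorem 4.1, $\widetilde K_0(Z)$ and the groups $CH^i(Z)$ for $i\ge1$ are $\mathbb Q$-vector spaces. The Chern character therefore identifies $K_0^{(i)}(R)$ with $CH^i(Z)$. By Newton's identities, it suffices to show that $(c_1,\dots,c_r)$ is a bijection from isomorphism classes of rank $r$ bundles to $\prod_{i=1}^rCH^i(Z)$.

The group $\operatorname{Pic}(Z)$ acts compatibly on both sets: by tensor product on one side, and by the formula for the Chern classes of a twist on the other. Since $\operatorname{Pic}(Z)$ is uniquely divisible, each orbit has exactly one element with $c_1=0$. By (F2), it is thus enough to show that the Chern class map
$$c:BSL_r\to\mathcal K_r=\prod_{i=2}^rK(\mathbb Z(i),2i)$$
induces a bijection on homotopy classes of maps from $Z$. This is trivial for $r=1$, so let $r\geq2$. Both spaces are simply connected.

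The space $BSL_{r-1}$ is equivalent to the complement of the zero section in the universal bundle over $BSL_r$. The Thom class gives a nullhomotopy of $c_r$ on this complement. We obtain a map of fibre sequences
$$\begin{array}{ccccc}\mathbb A^r\setminus0&\to&BSL_{r-1}&\to&BSL_r\\ \downarrow&&\downarrow&&\downarrow\\ K(\mathbb Z(r),2r-1)&\to&\mathcal K_{r-1}&\to&\mathcal K_r,\end{array}$$
whose left arrow is the fundamental class, up to sign. By (F5), induction on $r$ and the five lemma, $c$ is an isomorphism on rationalized homotopy sheaves over $k(\sqrt{-1})$. So the homotopy sheaves of its fibre are negligible.

For $r=2$, the map $\pi_2(c)$ is the surjection $\mathbf K_2^{MW}\to\mathbf K_2^M$, up to sign. Since $\pi_2\mathcal K_r=\pi_2\mathcal K_2$, the map $\pi_2(c)$ is surjective for all $r\ge2$. So the fibre of $c$ is simply connected.

By Proposition 4.3, all homotopy fibres of $BSL_r(Z)\to\mathcal K_r(Z)$ are nonempty and connected. This gives the required bijection. ∎
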